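\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\rsw}{rsw}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\cha}{char}

\title{Local-global principles for wild Galois cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be the function field of a curve over an excellent henselian discrete valuation ring, or the fraction field of a two-dimensional excellent henselian local domain. We prove that for $n>1$, a class in $H^n(F,\Z/m(n-1))$ is zero if it vanishes at every codimension one point of a regular model of $F$. The integer $m$, the residue field and the regular model are arbitrary. In particular the residue characteristic may divide $m$, and the reduction need not be semistable. We deduce Hasse principles for quadratic forms, reduced norms and torsors in every residue characteristic. The proof combines a Mayer-Vietoris argument with a convexity property of Kato's Swan conductor.
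\end{abstract}

\maketitle

\section{Introduction}

This paper establishes a local-global principle for the Galois cohomology of two-dimensional fields with arbitrary finite coefficients, including those of order divisible by the residue characteristic. Through cohomological invariants, it gives Hasse principles for other algebraic objects in which no characteristic has to be excluded.

The model for such statements is the fact that a Brauer class over a global field is determined by its localizations. For fields of higher dimension, Kato \cite{Ka86} replaced the $m$-torsion of the Brauer group by the groups
\[H^n_m(F)=H^n(F,\Z/m(n-1)).\]
His work gives a local-global principle for $H^3_m$ over function fields of curves over local fields, and Saito's class field theory \cite{Sai} gives an analog for two-dimensional local rings with finite residue field. Colliot-Th\'el\`ene asked whether, for these two kinds of fields, the principle holds for every $n>1$ and every residue field (see \cite[Section~1]{Hu}, where $m$ is taken invertible in the residue field).

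In that tame case the answer is yes. In equal characteristic this was proved by Harbater, Hartmann and Krashen for curves over complete discretely valued fields \cite[Theorem~3.3.6]{HHK}, and by Hu for both kinds of fields \cite{Hu}. Sakagaito \cite{Sak1} extended it to mixed characteristic. Each of these proofs rests on the Gersten conjecture for the local rings of a regular model.

Much less is known in the wild case, in which the residue characteristic $p$ divides $m$. The case $n=2$ concerns Brauer groups and follows from \cite{COP}. For $n>2$ and a general residue field, the results known to us are those of Sakagaito \cite{Sak2,Sak3}, which require a smooth or semistable model. One cannot reduce to that situation by restriction and corestriction, since semistable reduction may need an extension of degree divisible by $p$. Nor is a Gersten theorem available for general regular local rings at the prime $p$. Indeed its analog for $K$-theory with finite coefficients is false for ramified rings \cite{Feld}.

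\subsection{Results}

We settle the wild case in general. Let $A$ be an excellent henselian local ring. By a \emph{surface} over $A$ we mean an integral projective $A$-scheme of dimension two whose closed fiber has dimension at most one. The basic examples are flat projective curves over a discrete valuation ring $A$, and blow-ups of $\Spec A$ for a two-dimensional domain $A$.

\begin{thm*}[\ref{main}]
Let $\X$ be a regular surface over $A$ with function field $F$. Then for all $m\ge1$ and $n>1$, the natural map
\[H^n(F,\Z/m(n-1))\to\prod_{v\in\X^{(1)}}H^n(\widehat F_v,\Z/m(n-1))\]
is injective.
\end{thm*}

Here $\X^{(1)}$ is the set of codimension one points, and $\widehat F_v$ is the completion at $v$. If $\cha(F)$ divides $m$, the cohomology is that of Kato and Milne. The residue field may be imperfect of any $p$-rank, no roots of unity are assumed, and the closed fiber need not be reduced or have normal crossings. The theorem applies in particular to $\X=\Spec A$ when $A$ is regular of dimension two, however ramified $A$ may be.

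As applications, in Section~\ref{applications} we obtain local-global principles over $F$ for the hyperbolicity of quadratic forms of trivial discriminant, for reduced norms of algebras of square-free index, and for torsors that are detected by the Rost invariant.

\subsection{Methods and structure of the paper}

Section~\ref{points section} proves a local-global principle with respect to the points of the closed fiber, and then with respect to valuations of arbitrary rank. We use two techniques from \cite[Section~2.5]{HHK}: the kernel of the local-global map is identified with a Mayer-Vietoris obstruction one degree lower, and the norm residue theorem reduces this obstruction to degree one. The reduction there uses approximation modulo $m$-th powers, which fails when $\cha(F)$ divides $m$, so we use norms instead. As in \cite{Hu}, we work with sheaves on the closed fiber.

The main difficulty is to pass from the divisors on one regular model to all valuations, in mixed characteristic. In Section~\ref{swan section} we show that the Swan conductor of a class is a convex function of the monomial valuations at a normal crossing. (Compare \cite{Ked} for representations in characteristic $p$.) This bounds the poles of Kato's refined Swan conductor along one branch in terms of the behavior of the class along the other. Related integrality theorems appear in \cite{Ka89} and \cite{KM}. What we need is a sharper bound when the class vanishes along the second branch.

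In Section~\ref{divisors section} we attach to a locally trivial class an effective exceptional divisor $\Delta$ on a blow-up of $\X$, which records where the class is nonzero. The pole bounds give $(K+\Delta)\cdot\Delta\ge0$, where $K$ is the relative canonical divisor. As in Artin's criterion for rational singularities \cite{Art}, this forces $\Delta=0$. That argument takes the place of the Gersten conjecture.

\section{Local-global principles with respect to points and valuations}\label{points section}

The results of this section hold in all characteristics, with a single proof.

\subsection{Notation}

Let $L$ be a field. If $m$ is invertible in $L$, then $\Z/m(q)=\mu_m^{\otimes q}$. If $\cha(L)=p$ and $m=p^am'$ with $p\nmid m'$, then $\Z/m(q)=\mu_{m'}^{\otimes q}\oplus W_a\Omega^q_{\log}[-q]$. We write $K_q$ for Milnor $K$-theory. The norm residue theorem (\cite{Voe} and \cite[Section~2]{BK}) states that
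\begin{equation}\label{norm residue}
K_q(L)/m\xrightarrow{\ \sim\ }H^q(L,\Z/m(q)).
\end{equation}

For a valuation $w$ on $L$, we write $L_w$ for the \emph{henselization} and $\alpha_w$ for the restriction to $L_w$ of a class $\alpha$. If $\Y$ is a normal surface over $A$ with function field $F$, and $y\in\Y$, then $F_y$ is the fraction field of the henselization $\OO^h_{\Y,y}$. For a codimension one point $v$, the map $H^n_m(F_v)\to H^n_m(\widehat F_v)$ is injective (see \cite[Lemma~21]{Ka82a} for the $p$-part in characteristic $p$). So we may work with henselizations throughout.

We let $k$ be the residue field of $A$. We use resolution of singularities for surfaces \cite{Lip}, and embedded resolution of curves on regular surfaces by blowing up closed points.

\subsection{Mayer-Vietoris and the points of the closed fiber}

Fix a prime $\ell$ and a normal surface $\Y$ over $A$, with closed fiber $Y$ and function field $F$. Let $\mathcal H^j(q)$ be the pullback to the Nisnevich site of $Y$ of the sheaf associated to
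\[U\mapsto H^j(U\times_\Y\Spec F,\Z/\ell(q)).\]
If $U$ is \'etale over $\Y$ and $u\in U$ lies over $Y$, the stalk at $u$ is $H^j(F_u,\Z/\ell(q))$, where $F_u$ is the fraction field of $\OO^h_{U,u}$. Put $\KK_q=\mathcal H^q(q)$. By \eqref{norm residue}, its stalks are the groups $K_q(F_u)/\ell$.

\begin{lem}\label{MV}
The kernel of $H^{q+1}_\ell(F)\to\prod_{y\in Y}H^{q+1}_\ell(F_y)$ is isomorphic to $H^1(Y_{\rm Nis},\KK_q)$.
\end{lem}

\begin{proof}
Let $g:\Spec F\to\Y$ and $i:Y\to\Y$ be the inclusions. By proper base change, $H^j(F,\Z/\ell(q))$ is the \'etale hypercohomology of $i^*Rg_*\Z/\ell(q)$ on $Y$. Push this complex forward to the Nisnevich site. The \'etale cohomology of a henselian local scheme is that of its closed point, so comparing stalks shows that the resulting complex has cohomology sheaves $\mathcal H^j(q)$. Since $\dim Y\le1$, Nisnevich cohomology vanishes above degree one, and we obtain an exact sequence
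\[0\to H^1(Y_{\rm Nis},\KK_q)\to H^{q+1}_\ell(F)\to H^0(Y_{\rm Nis},\mathcal H^{q+1}(q)).\]
A section of a Nisnevich sheaf is zero if and only if its germs at all $y\in Y$ are zero.
\end{proof}

\begin{thm}\label{points}
For $n>1$, the map $H^n_\ell(F)\to\prod_{y\in Y}H^n_\ell(F_y)$ is injective.
\end{thm}

\begin{proof}
First let $n=2$, and let $\beta\in\Br(F)$ lie in the kernel. After resolving singularities we may assume that $\Y$ is regular. Let $c\in\Y^{(1)}$. If $c\notin Y$, then the closure of $c$ is finite over $A$, hence is local and henselian, and so $F_y\subseteq F_c$ for its closed point $y$. Thus $\beta_c=0$ for every $c\in\Y^{(1)}$, and $\beta\in\Br(\Y)$ by purity. Since $\Br(\OO^h_{\Y,y})$ injects into $\Br(F_y)$, the restriction $\beta|_Y$ is trivial locally in the Nisnevich topology. It therefore comes from $H^2(Y_{\rm Nis},\mathbb G_{\rm m})=0$. For a regular two-dimensional scheme that is proper over a henselian local ring, with closed fiber of dimension at most one, the map $\Br(\Y)\to\Br(Y)$ is injective \cite[Theorem~1.8]{COP}. So $\beta=0$.

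Now let $q=n-1\ge1$. Take a finite separable extension $F'/F$ and an element $\xi\in K_{q-1}(F')$. The normalization of $\Y$ in $F'$ is a normal surface over $A$. Let $Y'$ be its closed fiber, $f:Y'\to Y$ the projection, and $\KK_1'$ the corresponding sheaf on $Y'$. Since $f$ is finite, $f_*$ is exact, and $f_*\KK'_1$ has stalks $(F'\otimes_FF_u)^\times/\ell$. By Lemma~\ref{MV} and the case $n=2$,
\[H^1(Y_{\rm Nis},f_*\KK_1')=H^1(Y'_{\rm Nis},\KK'_1)=0.\]
Norms in Milnor $K$-theory commute with \'etale base change. So $a\mapsto N_{F'/F}(\{a\}\cdot\xi)$ defines a map of sheaves $f_*\KK_1'\to\KK_q$.

The sum of these maps over all pairs $(F',\xi)$ is surjective. Indeed, given a symbol $\{a_1,\dots,a_q\}$ over $F_u$, take $F'=F(a_2,\dots,a_q)\subseteq F_u$ and $\xi=\{a_2,\dots,a_q\}$. The inclusion of $F'$ in $F_u$ makes $F_u$ a direct factor of $F'\otimes_FF_u$, and the symbol is the image of the element that equals $a_1$ in this factor and $1$ in the others. The functor $H^1(Y_{\rm Nis},-)$ is right exact and commutes with direct sums. Hence $H^1(Y_{\rm Nis},\KK_q)=0$, and Lemma~\ref{MV} completes the proof.
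\end{proof}

\subsection{Valuations of arbitrary rank}

The next step is the cohomological form of a comparison made for rational points in \cite{HHKP}.

\begin{cor}\label{valuations}
Let $\Y$ be a regular surface over $A$, let $n>1$, and let $\alpha\in H^n_\ell(F)$. If $\alpha_w=0$ for every valuation $w$ on $F$ centered at a point of $Y$, then $\alpha=0$.
\end{cor}

\begin{proof}
Call $y\in Y$ \emph{bad} if $\alpha$ is nonzero over $F_y$. The generic point of a curve in $Y$ is not bad. So the section of $\mathcal H^n(n-1)$ defined by $\alpha$ vanishes on a Nisnevich neighborhood of that point, to which all but finitely many points of the curve lift. Thus there are only finitely many bad points, and they are closed.

Blow them up, and repeat. Every bad point of a blow-up lies over a bad point. If at some stage there are no bad points, then $\alpha=0$ by Theorem~\ref{points}. Otherwise K\"onig's lemma gives an infinite sequence of bad points $y_0,y_1,\dots$, each on the exceptional curve over the previous one. The union of their local rings is the ring of a valuation $w$ \cite[Lemma~12]{Abh}. Then $F_w$ is the direct limit of the fields $F_{y_i}$, so $\alpha_w\ne0$. This is a contradiction.
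\end{proof}

\section{Swan conductors at a normal crossing}\label{swan section}

We now fix a prime $p$ and an integer $n>1$, and study classes in $H^n_p$ near a closed point of residue characteristic $p$. Differential forms are absolute unless a base is indicated. The goal is Proposition~\ref{poles}.

\subsection{Kato's conductors}\label{kato}

For a field $\kappa$ of characteristic $p$, the group $H^{j+1}_p(\kappa)$ is the quotient of $\Omega^j_\kappa$ by the exact forms and the forms $(x^p-x)\dlog y_1\wedge\dots\wedge\dlog y_j$. We put $H^0_p(\kappa)=0$.

Let $L$ be henselian for a normalized discrete valuation $v$, with excellent valuation ring, maximal ideal $\m_v=(\pi)$, and residue field $\kappa(v)$ of characteristic $p$. The space $\omega_v$ of logarithmic differentials is spanned over $\kappa(v)$ by the elements $\dlog a$ with $a\in L^\times$, and
\[\omega_v=\Omega^1_{\kappa(v)}\oplus\kappa(v)\dlog\pi.\]
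Kato attaches to each $\alpha\in H^j_p(L)$ an integer $\sw(\alpha)\ge0$, the \emph{Swan conductor}. The classes with $\sw\le r$ form a subgroup. For $r>0$ he defines on this subgroup a homomorphism $\rsw_r$ with values in $(\m_v^{-r}/\m_v^{1-r})\otimes\bigwedge^j\omega_v$, whose kernel consists of the classes with $\sw<r$. We use the following facts from \cite[Sections~4--6]{Ka89}, which build on \cite[Section~5]{BK}. See \cite[Section~2]{BN} for an exposition of the theory.

\begin{itemize}
\item[(K1)] The classes with $\sw=0$ are exactly those split by an unramified extension. Each can be written uniquely as $\iota(a)+\iota(b)\cup\{\pi\}$, with $a\in H^j_p(\kappa(v))$ and $b\in H^{j-1}_p(\kappa(v))$. Here $\iota$ sends $\chi\cup\{\bar u_2,\dots,\bar u_j\}$ to the product of the unramified lift of the character $\chi$ with $\{u_2,\dots,u_j\}$.

\item[(K2)] In an algebraic extension with separable residue extension and finite ramification index $e$ prime to $p$, the Swan conductor is multiplied by $e$, and $\rsw_{er}$ is the image of $\rsw_r$.

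\item[(K3)] Suppose that $\cha(L)=0$ and that $L$ contains a primitive $p$-th root of unity $\zeta$. Put $\lambda=(\zeta-1)^p$, and use $\zeta$ and \eqref{norm residue} to identify $H^n_p(L)$ with $K_n(L)/p$. For $0\le r<v(\lambda)$, the subgroup $\sw\le r$ is generated by the symbols $\{1+x,a_2,\dots,a_n\}$ with $x\ne0$ and $v(x)\ge v(\lambda)-r$. If $r>0$, then on these symbols
\[\rsw_r\{1+x,a_2,\dots,a_n\}=\pm\lambda^{-1}x\,\dlog x\wedge\dlog a_2\wedge\dots\wedge\dlog a_n.\]
Every class has $\sw\le v(\lambda)$, and
\[\rsw_{v(\lambda)}\{a_1,\dots,a_n\}=\pm\lambda^{-1}\dlog a_1\wedge\dots\wedge\dlog a_n.\]
The signs do not depend on the symbol.
\end{itemize}

We will also use the identity
\begin{equation}\label{AS}
(1+(\zeta-1)T)^p=1+\lambda f(T),
\end{equation}
where $f\in\Z[\zeta][T]$ is monic and congruent to $T^p-T$ modulo $\zeta-1$. In a henselian local ring containing $\zeta$, with residue characteristic $p$ and maximal ideal $\m$, it shows that $1+\lambda\m$ consists of $p$-th powers. It also shows that the Kummer character of $1+\lambda x$ is the unramified lift of the Artin-Schreier character of $\bar x$.

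\subsection{Monomial symbols and their leading forms}

\begin{defn}
A \emph{chart} is a two-dimensional excellent henselian regular local ring $R$ of mixed characteristic $(0,p)$ containing $\zeta$, together with regular parameters $s,t$ such that $\lambda$ is a unit times a monomial in $s$ and $t$.
\end{defn}

Fix a chart, with maximal ideal $\m$, residue field $\kappa$ and fraction field $L$, and identify $H^n_p(L)$ with $K_n(L)/p$. For $\gamma\in\Z^2$ write $z^\gamma=s^{\gamma_1}t^{\gamma_2}$. Let $\eps\in p\N^2$ be the exponent for which $\lambda\in z^\eps R^\times$. Then $p\in z^{\eps-\eps/p}R^\times$. The group $M=R[1/st]^\times$ consists of the elements $uz^\gamma$ with $u\in R^\times$ and $\gamma\in\Z^2$. Put
\[V=\Omega^1_\kappa\oplus\kappa\dlog s\oplus\kappa\dlog t,\qquad
\dlog(uz^\gamma)=\dlog\bar u+\gamma_1\dlog s+\gamma_2\dlog t.\]

\begin{defn}
For $0\ne\gamma\in\N^2$, a \emph{term of exponent $\gamma$} is a finite formal sum of symbols $\{1+z^\gamma x,m_2,\dots,m_n\}$ with $x\in R$ and $m_i\in M$. Its \emph{leading form} is the sum of the corresponding elements
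\[(d\bar x+\bar x\dlog z^\gamma)\wedge\dlog m_2\wedge\dots\wedge\dlog m_n\in\textstyle\bigwedge^nV.\]
A \emph{term of exponent $0$} is a finite formal sum of symbols $\{m_1,\dots,m_n\}$ with $m_i\in M$. Its leading form is the sum of the elements $\dlog m_1\wedge\dots\wedge\dlog m_n$. We write $U^\gamma\subseteq H^n_p(L)$ for the group of classes of terms of exponent $\gamma$, and we put $U^{\gamma+}=U^{\gamma+(1,0)}+U^{\gamma+(0,1)}$.
\end{defn}

The next two lemmas are two-variable versions of computations in \cite[Section~4]{BK}. Extend $d$ from $\Omega^\bullet_\kappa$ to $\bigwedge V$ by declaring $\dlog s$ and $\dlog t$ to be closed, and put $D_\gamma\eta=d\eta+\dlog z^\gamma\wedge\eta$.

\begin{lem}\label{phi}
For $\gamma\ne0$ there is an additive surjection $\phi:\bigwedge^{n-1}V\to U^\gamma/U^{\gamma+}$ with
\[\phi(\bar x\dlog m_2\wedge\dots\wedge\dlog m_n)=\{1+z^\gamma x,m_2,\dots,m_n\}.\]
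It vanishes on the image of $D_\gamma$.
\end{lem}

\begin{proof}
We check three properties of the symbol on the right, modulo $U^{\gamma+}$.

First, it depends only on $\bar x$, and it does so additively. This holds because the group $1+z^\gamma\m$ is generated by $1+z^\gamma sR$ and $1+z^\gamma tR$.

Second, it vanishes if some $m_i$ lies in $1+\m$. That group is generated by the elements $1+b$ with $b\in sR^\times\cup tR^\times$, since for a non-unit $y$ we have $1+sy=(1+s)\bigl(1+s\frac{y-1}{1+s}\bigr)$, and similarly for $t$. For such a $b$, put $a=z^\gamma x$ and $c=-b(1+a)\in M$. Then $1-c=(1+b)\bigl(1+\frac{ab}{1+b}\bigr)$. The Steinberg relations $\{1-c,c\}=0$ and $\{1+b,-b\}=0$ now give
\[\{1+a,1+b\}=\Bigl\{1+\frac{ab}{1+b},\,c\Bigr\},\]
which proves the claim. Since $-1$ is a $p$-th power or lies in $1+\m$, it follows that the symbol is alternating in the $m_i$.

Third, for $x\in R^\times$ the Steinberg relation gives
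\begin{equation}\label{steinberg}
\{1+z^\gamma x,x,m_3,\dots,m_n\}\equiv-\{1+z^\gamma x,z^\gamma,m_3,\dots,m_n\},
\end{equation}
and the right side is additive in $\bar x$.

By \cite[Lemma~4.2]{BK}, $\Omega^j_\kappa$ is the quotient of $\kappa\otimes_\Z\bigwedge^j_\Z\kappa^\times$ by the relations which say that $x\mapsto x\otimes(x\wedge y_2\wedge\dots\wedge y_j)$, extended by $0\mapsto0$, is additive. Now $\bigwedge V$ is the direct sum of four copies of $\Omega^\bullet_\kappa$, indexed by $1$, $\dlog s$, $\dlog t$ and $\dlog s\wedge\dlog t$. The three properties define $\phi$ on each summand, and the formula for general $m_i$ follows by multilinearity. Finally, \eqref{steinberg} says that $\phi$ kills $D_\gamma(\bar x\dlog m_3\wedge\dots\wedge\dlog m_n)$.
\end{proof}

\begin{lem}\label{removal}
Suppose that a term of exponent $\gamma$ has leading form zero. If $\gamma=0$ or $\gamma\notin p\N^2$, then its class lies in $U^{\gamma+}$. Otherwise its class lies in $U^{\gamma+}+U^{\gamma^*}$, where
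\[\gamma^*=\eps+(\gamma-\eps)/p.\]
\end{lem}

\begin{proof}
Let $\gamma=0$. Symbols with entries in $M$ lie in $U^{0+}$ if one entry is in $1+\m$, and hence also if two entries are equal. So lifting units and multiplying by $1$, $\{s\}$, $\{t\}$, $\{s,t\}$ gives a surjection
\[K_n(\kappa)/p\oplus(K_{n-1}(\kappa)/p)^2\oplus K_{n-2}(\kappa)/p\to U^0/U^{0+}.\]
Expanding the term multilinearly gives a preimage of its class, and $\dlog$ sends this preimage to the leading form. Since $\dlog:K_j(\kappa)/p\to\Omega^j_\kappa$ is injective \cite[Theorem~2.1]{BK}, the preimage is zero.

Let $\gamma\ne0$. The class of the term is $\phi(\eta)$ modulo $U^{\gamma+}$, for a form $\eta$ such that $D_\gamma\eta$ is the leading form. So $D_\gamma\eta=0$. If $p\nmid\gamma_1$, let $h$ be contraction with the coordinate function of $\dlog s$ on $V$. Then $D_\gamma h+hD_\gamma=\gamma_1$, so $\eta$ is in the image of $D_\gamma$ and $\phi(\eta)=0$. The case $p\nmid\gamma_2$ is the same.

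If $\gamma=p\gamma'$, then $D_\gamma=d$. By the Cartier isomorphism, $\eta$ is an exact form plus a sum of forms $\bar x^p\dlog m_2\wedge\dots\wedge\dlog m_n$. The result follows because
\[(1+z^{\gamma'}x)^p\in(1+z^\gamma x^p)(1+pz^{\gamma'}R)\quad\text{and}\quad pz^{\gamma'}R=z^{\gamma^*}R.\qedhere\]
\end{proof}

\subsection{Convexity}

For a rational number $\tau>0$, let $v_\tau$ be the monomial valuation on $L$ with $v_\tau(s)=1$ and $v_\tau(t)=\tau$. It comes from a curve obtained by repeatedly blowing up nodes of the total transform of $st=0$. There is a basis $y,\pi$ of the group of Laurent monomials in $s,t$ such that $\pi$ is a uniformizer for $v_\tau$ and the residue field is the rational function field $\kappa(y)$. Hence
\begin{equation}\label{omega}
\omega_{v_\tau}=V\otimes_\kappa\kappa(y).
\end{equation}
For $\alpha\in H^n_p(L)$ we abbreviate $\alpha_{v_\tau}$ to $\alpha_\tau$, and we put
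\[\sigma_\alpha(\tau)=v_\tau(\pi)\cdot\sw(\alpha_\tau),\qquad
l_\gamma(\tau)=v_\tau(\lambda/z^\gamma)=(\eps_1-\gamma_1)+(\eps_2-\gamma_2)\tau.\]
Whenever we write a class as a sum of terms, we merge the terms that have the same exponent.

\begin{lem}\label{compute}
Let $\tau>0$ be rational.
\begin{enumerate}
\item[(a)] Let $\alpha$ be a sum of terms, and let $r$ be the largest value of $l_\gamma(\tau)$ among their exponents. Then $\sigma_\alpha(\tau)\le\max(r,0)$. Equality holds if some term with $l_\gamma(\tau)=r$ has nonzero leading form.
\item[(b)] The map $U^\eps\to H^n_p(L_{v_\tau})$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The inequality follows from (K3), so we may assume that $r>0$. By (K3), the refined conductor at level $r/v_\tau(\pi)$ is $\pm\sum\lambda^{-1}z^\gamma\rho_\gamma$. Here the sum is over the exponents with $l_\gamma(\tau)=r$, and $\rho_\gamma$ is the leading form. The monomials $z^\gamma$ that occur are distinct powers of $y$ times a common power of $\pi$. By \eqref{omega}, the sum is zero only if each $\rho_\gamma$ is zero.

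(b) By \eqref{AS} we have $U^{\eps+}=0$. Rescale the map $\phi$ of Lemma~\ref{phi}, so that its symbols begin with $1+\lambda x$. The ratio $\lambda/z^\eps$ is the $p$-th power of a unit, so the rescaled map still kills exact forms. By \eqref{AS} it also kills the forms $(\bar x^p-\bar x)\dlog m_2\wedge\dots\wedge\dlog m_n$. Using the basis $\dlog y,\dlog\pi$ in place of $\dlog s,\dlog t$, we obtain a surjection
\[H^n_p(\kappa)\oplus H^{n-1}_p(\kappa)\oplus H^{n-1}_p(\kappa)\oplus H^{n-2}_p(\kappa)\to U^\eps.\]
Up to signs, the image of $(c_0,c_1,c_2,c_3)$ in $H^n_p(L_{v_\tau})$ is
\[\iota(c_0+c_1\cup\{y\})+\iota(c_2+c_3\cup\{y\})\cup\{\pi\}.\]
If this is zero then all $c_i$ are zero, by (K1) applied to $v_\tau$ and then to the $y$-adic valuation on $\kappa(y)$.
\end{proof}

\begin{prop}\label{convex}
Let $\alpha\in U^0$.
\begin{enumerate}
\item[(a)] The function $\sigma_\alpha$ is convex and piecewise linear.
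\item[(b)] Suppose that $\sigma_\alpha$ is identically zero and that $\alpha_{\tau_0}=0$ for some $\tau_0$. Then $\alpha_w=0$ for every real-valued valuation $w$ on $L$ that dominates $R$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a compact interval $I\subset(0,\infty)$ of positive length, and put $N(\gamma)=\max_Il_\gamma$. Only finitely many $\gamma\in\N^2$ have $N(\gamma)>0$. For such a $\gamma$, the exponents $\gamma+(1,0)$, $\gamma+(0,1)$ and $\gamma^*$ all have smaller $N$, since $l_{\gamma^*}=l_\gamma/p$. Start with a term of exponent $0$ representing $\alpha$, and apply Lemma~\ref{removal} in order of decreasing $N$. After finitely many steps, $\alpha$ is written as a sum of terms in which each term with $N(\gamma)>0$ has nonzero leading form. Let $S$ be the set of exponents that occur. By Lemma~\ref{compute}(a),
\[\sigma_\alpha(\tau)=\max\Bigl(0,\ \max_{\gamma\in S}l_\gamma(\tau)\Bigr)\quad\text{for rational }\tau\in I.\]
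This proves (a).

For (b), choose $I$ with $\tau_0$ and $w(t)/w(s)$ in its interior. Each $l_\gamma$ with $\gamma\in S$ is $\le0$ on $I$, so it is negative on the interior unless $\gamma=\eps$. By \eqref{AS}, the terms of exponent other than $\eps$ therefore vanish over both $L_{v_{\tau_0}}$ and $L_w$. The class of the term of exponent $\eps$ then vanishes at $v_{\tau_0}$, and so it is zero by Lemma~\ref{compute}(b). Hence $\alpha_w=0$.
\end{proof}

\subsection{Poles of the refined conductor}

Write $L_s$ and $L_t$ for the henselizations of $L$ at the primes $(s)$ and $(t)$. Let $R_j$ be the henselization of $R[s/t^j]$ at the ideal $(s/t^j,t)$. It is a chart with parameters $s/t^j$ and $t$. Since $R/s$ is henselian, the union of the $R_j$ is the ring of the rank two valuation on $L_s$ obtained by composing the $s$-adic valuation with the valuation of $R/s$. So each element of $L_s^\times$ is, for large $j$, a unit of $R_j$ times a Laurent monomial in $s,t$. For $\tau<1/j$, the ring $R_j$ lies in $L_{v_\tau}$, and $v_\tau$ is one of its monomial valuations. The symmetric statements hold for $L_t$ and large $\tau$.

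If $s$ divides $p$, let $W\subset\omega_s$ be the $R/s$-submodule spanned by $\dlog L_s^\times$. It is spanned by $\dlog s$, $\dlog t$ and $\Omega^1_{R/s}$.

\begin{prop}\label{poles}
Let $\alpha\in U^0$, suppose that $s$ divides $p$, and put $r=\sw(\alpha_s)$. Let $\delta$ be an integer such that either
\begin{enumerate}
\item[(i)] $\delta=0$ and $\alpha_t=0$; or
\item[(ii)] $t$ divides $p$ and $\delta=\sw(\alpha_t)+1$.
\end{enumerate}
Then the following hold.
\begin{enumerate}
\item[(a)] If $r>0$, then $s^r\rsw_r(\alpha_s)\in t^{1-\delta}\bigwedge^nW$.
\item[(b)] If $r=0$ and $\delta=0$, then $\alpha_s=0$.
\item[(c)] If $r=0$ and $\delta=1$, then $\alpha_s=\iota(a)+\iota(b)\cup\{s\}$, where $a$ and $b$ have Swan conductor zero for the valuation of $R/s$.
\end{enumerate}
\end{prop}

\begin{proof}
We first bound the slopes of $\sigma_\alpha$ by considering large $\tau$. In case (i), we have $\alpha_\tau=0$ for all large $\tau$. By convexity, $\sigma_\alpha$ then has negative slope wherever it is positive. In case (ii), we claim that $\sigma_\alpha(\tau)\le(\delta-1)\tau+C$ for large $\tau$ and some constant $C$. If $\delta-1=\eps_2$, this is the bound $\sigma_\alpha(\tau)\le v_\tau(\lambda)$. Otherwise (K3) writes $\alpha_t$ as a sum of symbols $\{1+x,\dots\}$ in which $x$ has $t$-adic order at least $\eps_2-\delta+1$. This expression remains valid over $L_{v_\tau}$ for large $\tau$, and (K3) gives the claim. By convexity, all slopes are then at most $\delta-1$. So in both cases,
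\begin{equation}\label{slope}
\sigma_\alpha\text{ has slope less than }\delta\text{ wherever it is positive.}
\end{equation}

Next we consider small $\tau$. Put $i=\eps_1-r$. By (K3) for $L_s$, we may choose $j$ so that $\alpha$ is a sum of terms for the chart $R_j$ whose exponents all satisfy $\gamma_1\ge i$. We continue to write exponents with respect to $s,t$, so that $\gamma_2$ may be negative, and we order them lexicographically. We claim that the terms can be chosen so that every exponent satisfies
\begin{equation}\label{lex}
\gamma\ge(i,\ \eps_2+1-\delta).
\end{equation}

Suppose that the smallest exponent $\gamma$ violates \eqref{lex}. Then $l_\gamma(\tau)=r+c\tau$ with $c\ge\delta$, and in particular $\gamma\le\eps$. For small $\tau$, this $\gamma$ is the only exponent at which $l_\gamma(\tau)$ is maximal.

If $\gamma<\eps$, then $l_\gamma(\tau)>0$. Were the leading form nonzero, Lemma~\ref{compute}(a) would give $\sigma_\alpha=l_\gamma$ for small $\tau$, contradicting \eqref{slope}. So Lemma~\ref{removal} applies in $R_j$, and it replaces the term by terms with exponents among $\gamma+(1,-j)$, $\gamma+(0,1)$ and $\gamma^*$. These are all larger than $\gamma$; for $\gamma^*$ this uses $\gamma<\eps$.

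If $\gamma=\eps$, then $r=\delta=0$. Now $\sigma_\alpha$ vanishes for both small and large $\tau$, and hence everywhere. Proposition~\ref{convex}(b) shows that $\alpha_\tau=0$ for all $\tau$. For small $\tau$ the terms of larger exponent vanish at $v_\tau$, by \eqref{AS}. So the term of exponent $\eps$ has class zero by Lemma~\ref{compute}(b), and we discard it.

In either case the smallest exponent increases. Only finitely many exponents with first coordinate $i$ lie between the initial one and the bound in \eqref{lex}, so the claim follows.

For (a), apply the formulas in (K3) at the prime $(s)$. Terms with $\gamma_1>i$ contribute zero to $s^r\rsw_r(\alpha_s)$. A term with $\gamma_1=i$ contributes an element of $t^{\gamma_2-\eps_2}\bigwedge^nW$, and $\gamma_2-\eps_2\ge1-\delta$.

If $r=0$ and $\delta\le1$, all exponents are at least $\eps$, and the terms of exponent greater than $\eps$ vanish over $L_s$ by \eqref{AS}. For $\delta=0$ no other terms occur, which gives (b). For $\delta=1$, the class $\alpha_s$ is a sum of symbols $\{1+\lambda x,m_2,\dots,m_n\}$ with $x\in R_j$. So $a$ and $b$ are sums of products of symbols with Artin-Schreier characters of elements of $R/s$. These characters are unramified, which gives (c).
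\end{proof}

\section{Local-global principles with respect to discrete valuations}\label{divisors section}

We return to a regular surface $\X$ over $A$, with function field $F$. By a \emph{prime divisor} of $F$ we mean the discrete valuation defined by an integral curve on a surface obtained from $\X$ by finitely many blow-ups of closed points. By \cite[Proposition~3]{Abh}, a valuation centered at a closed point is a prime divisor if its residue field is transcendental over that of the point.

\subsection{The conductor divisor}\label{conductor}

In this subsection we assume that $\cha(F)=0$ and $\cha(k)=p$. We fix $n>1$ and a class $\alpha\in H^n_p(F)$ with $\alpha_v=0$ for all $v\in\X^{(1)}$.

By \eqref{norm residue}, $\alpha$ becomes a finite sum of symbols over $F(\zeta)$. Choose a reduced divisor $Z\subset\X$ that contains the locus $p=0$, such that the entries of these symbols are units on the normalization of $\X\smallsetminus Z$ in $F(\zeta)$. We call $\Y\to\X$ \emph{admissible} if it is a finite sequence of blow-ups of closed points and the reduced preimage $D$ of $Z$ has strict normal crossings. Admissible surfaces exist, and further blow-ups of them are admissible. So every prime divisor appears on one of them. Note that $D$ contains all closed points of $\Y$, and hence all exceptional curves.

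\begin{lem}\label{charts}
Let $y$ be a closed point of an admissible $\Y$, and let $s_0,t_0$ be regular parameters at $y$ with $D\subseteq\{s_0t_0=0\}$ locally. Put $e=p-1$. Then there is a chart $R$, obtained from a finite \'etale extension of $\OO^h_{\Y,y}$ by adjoining $s=s_0^{1/e}$ and $t=t_0^{1/e}$, such that $L/F_y$ is Galois of degree prime to $p$ and $\alpha_L\in U^0$.
\end{lem}

\begin{proof}
Write $-p=us_0^at_0^b$ with $u$ a unit. Let $R$ be a local factor of the ring obtained from $\OO^h_{\Y,y}$ by adjoining $e$-th roots of $u$, $s_0$ and $t_0$. It is regular with parameters $s,t$. The henselization of $\mathbb Q$ at $p$ contains $\mu_e$, and adjoining $(-p)^{1/e}$ to it is the same as adjoining $\zeta$. So $L/F_y$ is abelian of exponent dividing $e$, and $\zeta\in R$. Finally, $\lambda$ and the entries of our symbols are units in $R[1/st]$.
\end{proof}

Fix an admissible $\Y$. For an integral curve $C\subset\Y$, put $\delta_C=0$ if $\alpha_C=0$. If $\alpha_C\ne0$, then $C$ is exceptional over $\X$, hence of characteristic $p$, and we put $\delta_C=\sw(\alpha_C)+1$. The \emph{conductor divisor} is the effective exceptional divisor
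\[\Delta=\sum_C\delta_C\,C.\]

Let $G_1,\dots,G_h$ be the total transforms on $\Y$ of the exceptional curves of the successive blow-ups, and put $K=\sum G_i$. We compute degrees over $k$. The $G_i$ form a basis of the group of exceptional divisors, with $G_i\cdot G_j=0$ for $i\ne j$ and $G_i^2<0$. Each exceptional curve $E$ is a projective line over a finite extension $k_E$ of $k$, and
\begin{equation}\label{adjunction}
(K+E)\cdot E=-2[k_E:k]=\deg\Omega^1_{E/k_E}.
\end{equation}
Indeed, this holds when $E$ first appears, and later blow-ups do not change the left side.

\begin{prop}\label{inequality}
Every component $E$ of $\Delta$ satisfies $(K+\Delta)\cdot E\ge0$.
\end{prop}

\begin{proof}
Put $r=\sw(\alpha_E)=\delta_E-1$ and $\mathcal N=\OO_\Y(E)|_E$. Let $B=\sum B_y\,y$ be the restriction of $\Delta-\delta_EE$ to $E$. By \eqref{adjunction}, we must show that the line bundle
\[\mathcal L=\Omega^1_{E/k_E}\otimes\mathcal N^{\otimes r}(B)\]
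has non-negative degree.

At each closed point $y\in E$, apply Lemma~\ref{charts} with $s_0$ a local equation for $E$. Let $C$ be the curve defined near $y$ by $t_0$, so that $B_y=\delta_C$. By (K2), Proposition~\ref{poles} applies to the chart at $y$, with $\delta=0$ if $B_y=0$ and with $\delta=e(B_y-1)+1$ otherwise.

\smallskip

\textit{The case $r>0$.} The module $\Omega^1_{E,y}$ is free. The element $dt_0$ is nonzero in its fiber, because $\kappa(y)$ is formally smooth over $\mathbb F_p$. So this module has a basis $\{dt_0\}\cup\mathcal B$. The ring $R/s$ is obtained from $\OO_{E,y}$ by an ind-\'etale extension and the extraction of an $e$-th root of $t_0$. Hence $\{\dlog s_0,\dlog t_0\}\cup\mathcal B$ is a basis of $W$ over $R/s$.

By Proposition~\ref{poles}(a) and (K2), the coordinates of $s_0^r\rsw_r(\alpha_E)$ in the induced basis have order at least $(1-\delta)/e$ at $y$. These orders are integers, so they are at least $1-B_y$. Thus
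\begin{equation}\label{local bound}
s_0^r\rsw_r(\alpha_E)=\eta_0+\dlog s_0\wedge\eta_1,\qquad\eta_i\in t_0^{1-B_y}\,\Omega^{n-i}_E(\log y).
\end{equation}

The residue of $\rsw_r(\alpha_E)$, given locally by $\eta_1$, is a well-defined rational section of $\mathcal N^{\otimes r}\otimes\Omega^{n-1}_E$. If it is zero, then $\rsw_r(\alpha_E)$ is itself a rational section of $\mathcal N^{\otimes r}\otimes\Omega^n_E$. Either way we obtain a nonzero rational section $\eta$ of $\mathcal N^{\otimes r}\otimes\Omega^j_E$ for some $j\ge1$. Since
\[t_0\,\Omega^j_E(\log y)=t_0\,\Omega^j_E+dt_0\wedge\Omega^{j-1}_E,\]
the bound \eqref{local bound} has two consequences. First, $\eta$ is a global section of $\mathcal N^{\otimes r}(B)\otimes\Omega^j_E$. Second, for $y$ outside $B$, the image of $\eta$ in $\mathcal N^{\otimes r}\otimes\Omega^j_{\kappa(y)}$ is zero.

Now consider the exact sequence
\[0\to\Omega^j_{k_E}\otimes_{k_E}\OO_E\to\Omega^j_E\to\Omega^{j-1}_{k_E}\otimes_{k_E}\Omega^1_{E/k_E}\to0,\]
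twisted by $\mathcal N^{\otimes r}(B)$. There are infinitely many points $y$ outside $B$ with $\kappa(y)$ separable over $k_E$, and at each of them the fiber of the left term maps isomorphically to $\Omega^j_{\kappa(y)}$. If $\eta$ were a section of the left term, it would vanish at all these points and so would be zero. Hence $\eta$ has nonzero image in the right term, whose twist is a direct sum of copies of $\mathcal L$. So $\mathcal L$ has a nonzero global section, and $\deg\mathcal L\ge0$.

\smallskip

\textit{The case $r=0$.} We must show that $B$ has degree at least $2$ over $k_E$. Write $\alpha_E=\iota(a)+\iota(b)\cup\{s_0\}$. Put $c=b$ if $b\ne0$, and $c=a$ otherwise. Then $c$ is a nonzero element of $H^j_p(\kappa(E))$ for some $j\ge1$, and it does not depend on the uniformizer $s_0$. The fraction field of $R/s$ is a tame extension of $\kappa(E)_y$ of degree prime to $p$. So parts (b) and (c) of Proposition~\ref{poles} show that $c_y=0$ if $B_y=0$, and that $\sw(c_y)=0$ if $B_y=1$.

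Suppose that $B$ has degree at most $1$ over $k_E$. Then $c$ lies in the subgroup $H^j_{\rm tame}$ of classes with Swan conductor zero at every point. Izhboldin's theorem (\cite{Izh}; see also \cite[Section~4]{Tot}) gives an exact sequence
\[0\to H^j_p(k_E)\to H^j_{\rm tame}\to\bigoplus_yH^{j-1}_p(\kappa(y))\to H^{j-1}_p(k_E),\]
in which the last two maps are the residues and the sum of the corestrictions. The residues of $c$ vanish except possibly at one rational point, and hence they all vanish. So $c$ comes from $k_E$. It is trivial at a rational point outside $B$, so $c=0$ by (K1). This is a contradiction.
\end{proof}

\begin{prop}\label{all valuations}
We have $\alpha_w=0$ for every valuation $w$ on $F$ centered at a point of the closed fiber of $\X$.
\end{prop}

\begin{proof}
Let $\Y$ be admissible, and write $\Delta=\sum m_iG_i$ with $m_i\in\Z$. Proposition~\ref{inequality} gives
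\[0\le(K+\Delta)\cdot\Delta=\sum_im_i(m_i+1)\,G_i^2.\]
Since $G_i^2<0$, every $m_i$ is $0$ or $-1$. Then $-\Delta$ is effective, and so $\Delta=0$. As $\Y$ was arbitrary, $\alpha$ vanishes at every prime divisor of $F$.

Now fix an admissible $\Y$. We may assume that the center of $w$ on $\Y$ is a closed point $y$. Suppose that $w$ has a nontrivial proper coarsening $v$. If $v$ is centered on a curve, it is a prime divisor. If it is centered at $y$, then $w$ induces a nontrivial valuation on $\kappa(v)$ that is trivial on $\kappa(y)$, so again $v$ is a prime divisor. Since $F_v\subseteq F_w$, we get $\alpha_w=0$.

Otherwise $w$ is real-valued. Take a chart $R$ at $y$ as in Lemma~\ref{charts}. Each $v_\tau$ restricts to a prime divisor of $F$, so $\alpha_\tau=0$ for all $\tau$. We have $F_y\subseteq F_w$, and a compositum $LF_w$ is the henselization of $L$ at an extension of $w$ that dominates $R$. By Proposition~\ref{convex}(b), $\alpha$ vanishes over $LF_w$. This extension of $F_w$ has degree prime to $p$, so $\alpha_w=0$.
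\end{proof}

\subsection{The local-global principle for a regular model}

The remaining combinations of characteristics follow from known purity theorems. Case (i) below is covered by \cite{Sak1}, and we recall the argument for completeness.

\begin{lem}\label{easy cases}
Let $x$ be a closed point of $\X$, and let $\ell$ be a prime such that either
\begin{enumerate}
\item[(i)] $\ell\ne\cha(k)$; or
\item[(ii)] $\ell=\cha(F)$.
\end{enumerate}
If $\alpha\in H^n_\ell(F)$ satisfies $\alpha_v=0$ for all $v\in\X^{(1)}$, then $\alpha$ vanishes over $F_x$.
\end{lem}

\begin{proof}
Let $R=\OO^h_{\X,x}$, with residue field $\kappa$ and regular parameters $s,t$. The class $\alpha$ vanishes over the henselization of $F_x$ at each height one prime of $R$.

In case (i), $\alpha$ has no residues on the Dedekind ring $R[1/s]$, so it comes from $H^n(R[1/s],\mu_\ell^{\otimes(n-1)})$. By absolute purity \cite{Fuj}, every class in this group has the form $a+b\cup\{s\}$, where $a$ and $b$ lie in the cohomology of $R$, which is that of $\kappa$. Since $\alpha$ vanishes at $(s)$, both $a$ and $b$ vanish over the fraction field of $R/s$. As $R/s$ is a henselian discrete valuation ring, $a=b=0$.

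In case (ii), put $p=\ell$. The Gersten complex for logarithmic Hodge-Witt cohomology is exact over every regular local $\mathbb F_p$-algebra \cite[Theorem~4.1]{Shi}. So $\alpha$ comes from $H^1(R,\Omega^{n-1}_{\log})$. Since $R$ is henselian, reduction identifies this group with $H^n_p(\kappa)$ (see \cite[Section~4]{CMM}). By (K1), applied to $R/s$ and then at the prime $(s)$, a nonzero element of this group remains nonzero at $(s)$. So $\alpha$ vanishes over $F_x$.
\end{proof}

\begin{thm}\label{main}
Let $\X$ be a regular surface over an excellent henselian local ring, with function field $F$. Then for all $m\ge1$ and $n>1$, the natural map
\[H^n(F,\Z/m(n-1))\to\prod_{v\in\X^{(1)}}H^n(\widehat F_v,\Z/m(n-1))\]
is injective.
\end{thm}

\begin{proof}
First let $m=\ell$ be prime, and let $\alpha$ lie in the kernel. If $\ell\ne\cha(k)$ or $\ell=\cha(F)$, then $\alpha$ vanishes over $F_x$ for every point $x$ of the closed fiber. This is the hypothesis for points of codimension one, and it is Lemma~\ref{easy cases} for closed points. So $\alpha=0$ by Theorem~\ref{points}. In the remaining case $\cha(F)=0$ and $\ell=\cha(k)$, and $\alpha=0$ by Proposition~\ref{all valuations} and Corollary~\ref{valuations}.

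In general write $m=\ell m'$. For any field $L$, the map $K_{n-1}(L)/m\to K_{n-1}(L)/m'$ is surjective. So \eqref{norm residue} gives an exact sequence
\[0\to H^n_\ell(L)\to H^n_m(L)\to H^n_{m'}(L).\]
Apply this to $F$ and to each $\widehat F_v$, and use induction on $m$.
\end{proof}

The hypothesis $n>1$ cannot be dropped; see \cite[Section~6]{CPS}.

\section{Applications to quadratic forms and torsors}\label{applications}

We keep $\X$ and $F$ as in Theorem~\ref{main}. The passage from cohomology to other structures by means of invariants follows \cite{CPS}, \cite[Section~4]{HHK} and \cite{Hu}. For a general residue field, those arguments required the order of the invariant to be prime to the residue characteristic. Theorem~\ref{main} removes that restriction.

\subsection{Quadratic forms}

The following statement includes the cases in which $k$ or $F$ has characteristic $2$.

\begin{cor}
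Let $q$ be a nondegenerate quadratic form over $F$ of even dimension and trivial discriminant (trivial Arf invariant if $\cha(F)=2$). If $q$ is hyperbolic over $\widehat F_v$ for all $v\in\X^{(1)}$, then $q$ is hyperbolic.
\end{cor}

\begin{proof}
Let $I^n_{\rm q}(F)$ be the subgroup of the quadratic Witt group generated by the scalar multiples of $n$-fold Pfister forms. There are isomorphisms $I^n_{\rm q}(F)/I^{n+1}_{\rm q}(F)\cong H^n_2(F)$ that commute with field extension (\cite{OVV}, \cite{Ka82b}). By hypothesis $q\in I^2_{\rm q}(F)$. If $q\in I^n_{\rm q}(F)$ with $n>1$, then its invariant in $H^n_2(F)$ is locally trivial, so $q\in I^{n+1}_{\rm q}(F)$ by Theorem~\ref{main}. Finally, $\bigcap_nI^n_{\rm q}(F)=0$ by the Arason-Pfister Hauptsatz \cite[Section~23]{EKM}.
\end{proof}

\subsection{Reduced norms and torsors}

\begin{cor}
Let $D$ be a central simple $F$-algebra of square-free index. An element $a\in F^\times$ is a reduced norm from $D$ if and only if it is a reduced norm from $D\otimes_F\widehat F_v$ for all $v\in\X^{(1)}$.
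\end{cor}

\begin{proof}
Let $m$ be the index. Over any extension of $F$, the element $a$ is a reduced norm if and only if $[D]\cup\{a\}$ vanishes in $H^3_m$. This is \cite[Theorem~12.2]{MS}, together with \cite{Gil} for the $p$-part in characteristic $p$. Now apply Theorem~\ref{main}.
\end{proof}

\begin{cor}
Let $G$ be an absolutely almost simple simply connected group over $F$ whose Rost invariant has trivial kernel on $H^1(F,G)$. Then a $G$-torsor that is trivial over $\widehat F_v$ for all $v\in\X^{(1)}$ is trivial. If $\cha(F)=0$, this applies to quasi-split groups of type $E_6$ or $E_7$, in every residue characteristic.
\end{cor}

\begin{proof}
The Rost invariant takes values in $H^3_m$ for some $m$, and it commutes with field extension. By Theorem~\ref{main}, it vanishes on a locally trivial torsor. For the groups in the last sentence its kernel is trivial by \cite{Gar}.
\end{proof}

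\end{document}
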